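\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fD}{\mathfrak D}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Quot}{Quot}

\title{Algebraicity of wall-crossing in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a rational element of the tropical vertex group of any rank has algebraic factors with respect to every rational stability parameter. Rationality may be replaced by a one-sided condition on supports. It follows that every generalized cluster scattering diagram has algebraic wall-crossing at each rational point inside the cone of polynomial theta functions, which is the whole space when a reddening sequence exists. For acyclic seeds we give a finite system of equations for the wall-crossing at any rational point. We also obtain algebraicity of the Donaldson--Thomas series of all Jacobi-finite quivers with potential, and of local $\mathbb P^2$ on an open half-space. Finally, we show that the one-variable form of the algebraicity expectation is false for an acyclic quiver with three vertices.
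\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cluster scattering diagram \cite{GHKK} has two parts of very different character. On the cluster complex, each wall carries a copy of an exchange polynomial. Outside it, walls are typically dense, and their functions are infinite series produced one order at a time. These series record Gromov--Witten invariants \cite{GPS} and Euler characteristics of quiver moduli \cite{Rei10,Bri}, so one would like to know what functions they are.

Burcroff, Lee and Mou \cite{BLM} expressed every coefficient of a rank-2 wall-function as a count of tight gradings, and deduced that the coefficients are positive in all ranks. A complementary expectation, due to Kontsevich and Soibelman, is that the series themselves are algebraic functions; see \cite{Mai} for an account and for its role in physics. The first evidence was the formula for the central ray of the Kronecker diagram, conjectured in \cite{KS08} and proved by Reineke \cite{Rei11}. Reineke and Weist \cite{RW} found functional equations for the central ray of complete bipartite quivers. Algebraicity in rank two is the subject of a recent preprint of Tang \cite{Tan}. We know that preprint only through its citation in \cite{CS}, and we claim no priority in rank two.

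In this paper we treat all ranks. We are not aware of an earlier result covering all rational stability parameters in rank three or more, even for acyclic quivers. The correct statement turns out to concern all classes of a given slope together, since the series of a single ray can be transcendental. The main results are described in Sections~\ref{ss:factors}--\ref{ss:apps}.

\subsection{Algebraicity of the factors}\label{ss:factors}

Let $\Bbbk$ be a field of characteristic zero and $B=(b_{ij})$ a skew-symmetrizable $n\times n$ integer matrix. The tropical vertex group $G$ of $B$, recalled in Section~\ref{s:group}, consists of formal Hamiltonian automorphisms
\[
g(x_i)=x_iF_i,\qquad g(y_j)=y_j\prod_iF_i^{b_{ij}},\qquad F_i\in\Bbbk[[y_1,\dots,y_n]].
\]
We call $g$ \emph{rational} if every $F_i$ lies in $\Bbbk(y)$, and \emph{algebraic} if every $F_i$ is algebraic over $\Bbbk(y)$. Each $\theta\in\R^n$ gives a unique factorization
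\begin{equation}\label{eq:fact}
g=g_+\,g_0\,g_-,
\end{equation}
where the three factors involve only monomials $y^\alpha$ with $\theta\cdot\alpha$ positive, zero and negative, respectively. When $g$ comes from a consistent scattering diagram, $g_-$ is the transport from the positive chamber to $\theta$, and $g_0$ is the wall-crossing at $\theta$.

A power series is \emph{$\theta$-proper} if, for each $c\in\R$, only finitely many of its exponents $\alpha$ satisfy $\theta\cdot\alpha\le c$. Polynomials are $\theta$-proper for every $\theta$.

\begin{thm}\label{thm:main}
Let $g\in G$ and $\theta\in\Q^n$. Suppose that each $F_i$ is a quotient of two $\theta$-proper series with constant term $1$. Then $g_-$ and $g_0$ are algebraic. If $g$ is rational, then all three factors are algebraic for every $\theta\in\Q^n$.
\end{thm}

The first assertion assumes no algebraicity of $g$, and we will apply it to transcendental $g$. The algebraicity comes from the symplectic form. After the substitution $y_i\mapsto z^{\theta_i}y_i$, the factor $g_-$ becomes rational in $z$. Preservation of the symplectic form then forces its zeros and poles to solve a nondegenerate system of algebraic equations with constant coefficients.

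The idea of studying such factorizations through rational curves goes back to Kontsevich and Soibelman \cite{KS20}. Our nondegeneracy argument is a relative of the deformation theory of rational curves in log Calabi--Yau varieties used by Keel and Yu \cite{KY}.

\subsection{Generalized cluster scattering diagrams}\label{ss:cluster}

Let $\fD$ be the generalized cluster scattering diagram of $B$ with initial wall-functions $P_i(y_i)=1+p_{i,1}y_i+\dots+p_{i,\ell_i}y_i^{\ell_i}$. Let $\Theta\subseteq\Z^n$ index the theta functions that are Laurent polynomials, and let $\Theta_\R$ be the convex cone it generates.

\begin{thm}\label{thm:cluster}
Let $m$ be a rational point in the interior of $\Theta_\R$. Then the transport from the positive chamber to $m$ and the wall-crossing automorphism at $m$ are algebraic. This holds over $\Q(p_{i,s})$, and also after specializing the $p_{i,s}$ in any field of characteristic zero.
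\end{thm}

The cone $\Theta_\R$ always contains the convex hull of the cluster complex. It is all of $\R^n$ when there is a reddening sequence, and more generally when the full Fock--Goncharov conjecture holds. If all walls through $m$ lie in one hyperplane, the theorem says that the wall-function at $m$ is an algebraic function of one variable. The positivity theorem of \cite{BLM} is what allows us to verify the hypothesis of Theorem~\ref{thm:main}.

For acyclic seeds the equations can be written down from the seed alone. Suppose that $b_{ij}\ge0$ for $i<j$. Then the transport $g$ from the positive to the negative chamber is given by the polynomials
\begin{equation}\label{eq:acyclicF}
F_j=P_j\Bigl(y_j\prod_{i<j}F_i^{b_{ij}}\Bigr),\qquad j=1,\dots,n.
\end{equation}
For $\theta\in\Z^n$, let $-h_i$ be the minimum of $\theta\cdot\alpha$ on the exponents of $F_i$, and let $\ini F_i$ be the sum of the terms attaining it.

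\begin{thm}\label{thm:acyclic}
Suppose that $b_{ij}\ge0$ for $i<j$ and that each $P_i$ has $\ell_i$ distinct roots. For each $\theta\in\Z^n$ there are distinct nonzero elements $\zeta_{i,a}$, with $1\le i\le n$ and $1\le a\le h_i$, that form a nondegenerate solution of
\begin{equation}\label{eq:bethe}
P_i\Bigl(\zeta_{i,a}^{\theta_i}\,y_i\prod_{k\ne i}\prod_{c=1}^{h_k}\bigl(1-\zeta_{k,c}/\zeta_{i,a}\bigr)^{b_{ki}}\Bigr)=0
\end{equation}
and satisfy
\[
g_-(x_i)=x_i\prod_a(1-\zeta_{i,a}),\qquad g_0\Bigl(x_i\prod_a(-\zeta_{i,a})\Bigr)=x_i\ini F_i .
\]
\end{thm}

The system \eqref{eq:bethe} has the shape of Bethe ansatz equations. For seeds that are not acyclic, Proposition~\ref{prop:equations} gives a system of the same kind, but we do not identify its exponents and constants.

\subsection{Applications and limits}\label{ss:apps}

In Section~\ref{s:apps} we deduce the algebraicity of the following series.
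\begin{enumerate}
\item Every ray function produced by finitely many lines through the origin of the plane, when their functions are rational and their directions lie in an open half-plane (Corollary~\ref{cor:vertex}).
\item The Donaldson--Thomas series of any rational slope, for any quiver with potential whose Jacobian algebra is finite-dimensional (Corollary~\ref{cor:DT}). This includes all acyclic quivers.
\item The same series for the McKay quiver of an isolated cyclic quotient Calabi--Yau singularity of dimension three, on an open half-space of stability parameters (Corollary~\ref{cor:DT}). This includes local $\mathbb P^2$.
\end{enumerate}
In each case defined over $\overline\Q$, setting all variables equal gives a series whose coefficients satisfy a linear recurrence with polynomial coefficients and whose exponential growth rate is an algebraic number.

Three natural strengthenings of Theorem~\ref{thm:main} are false. One cannot allow irrational $\theta$, and one cannot weaken properness to a lower bound on $\theta\cdot\alpha$ (Section~\ref{ss:sharp}). Nor can one pass from $g_0$ to a single ray inside it: for the quiver $\bullet\rightrightarrows\bullet\leftleftarrows\bullet$, the series of the ray through $(1,2,1)$ at the symmetric stability parameter is transcendental (Proposition~\ref{prop:trans}).

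\subsection{Structure of the paper}

Section~\ref{s:group} introduces the group $G$ and its symplectic form. Theorem~\ref{thm:main} is proved in Section~\ref{s:alg} and Theorem~\ref{thm:cluster} in Section~\ref{s:cluster}. Section~\ref{s:acyclic} proves Theorem~\ref{thm:acyclic} and solves the equations for a family of examples. The applications are in Section~\ref{s:apps}.

\section{The tropical vertex group in higher rank}\label{s:group}

In this section we fix notation and record the two properties of $G$ used later: its factorizations and its invariant two-form.

\subsection{Definitions}

Fix positive integers $d_i$ with $b_{ij}d_j=-b_{ji}d_i$. Let $R=\Bbbk[[y_1,\dots,y_n]]$, with maximal ideal $\fm$, and let $\mathcal R=R[x_1^{\pm1},\dots,x_n^{\pm1}]$. Put $t_j=y_j\prod_ix_i^{-b_{ij}}$. For $\alpha\in\N^n$ and $m\in\R^n$ set
\[
\lambda_\alpha(m)=\sum_i\alpha_im_i/d_i .
\]
The form $\omega(\alpha,\beta)=\lambda_\alpha(B\beta)$ is skew-symmetric. For $\alpha\ne0$ define a continuous derivation of $\mathcal R$ by
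\[
\xi_\alpha(x^my^\beta)=\lambda_\alpha(m+B\beta)\,x^my^{\alpha+\beta}.
\]
It kills every $t_j$, and $[\xi_\alpha,\xi_\beta]=\omega(\alpha,\beta)\xi_{\alpha+\beta}$.

\begin{defn}
The \emph{tropical vertex group} $G$ consists of the automorphisms $\exp(\sum_{\alpha\ne0}c_\alpha\xi_\alpha)$ of $\mathcal R$, with $c_\alpha\in\Bbbk$.
\end{defn}

An element $g\in G$ fixes the $t_j$ and is determined by the series $F_i=g(x_i)/x_i\in1+\fm$. For $\theta\in\R^n$, the $\xi_\alpha$ with $\theta\cdot\alpha$ positive, zero or negative span three complementary subalgebras. Induction on the total degree gives the unique factorization \eqref{eq:fact}, in which the product is composition of automorphisms.

Let $\mathcal A$ be the field of elements of $\Frac\mathcal R$ that are algebraic over $\Bbbk(x,y)=\Bbbk(x,t)$. Then $g$ is algebraic if and only if $g(\mathcal A)\subseteq\mathcal A$.

\begin{lem}\label{lem:basis}
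Let $h\in G$ and $u_1,\dots,u_n\in\mathcal A$. If $u_1,\dots,u_n,t_1,\dots,t_n$ are algebraically independent and $h(u_i)\in\mathcal A$ for all $i$, then $h$ is algebraic.
\end{lem}

\begin{proof}
The field $\mathcal A$ has transcendence degree $2n$, so $x_i$ is algebraic over $\Bbbk(u,t)$. Hence $h(x_i)$ is algebraic over $\Bbbk(h(u),t)\subseteq\mathcal A$.
\end{proof}

\subsection{The symplectic identity}

Consider the nondegenerate two-form
\[
\Omega(x,t)=\sum_id_i\,d\log x_i\wedge d\log t_i+\frac12\sum_{i,k}d_ib_{ki}\,d\log x_i\wedge d\log x_k .
\]
Its contraction with $\xi_\alpha$ is $y^\alpha\sum_i\alpha_i\,d\log y_i=d(y^\alpha)$. Therefore $G$ preserves $\Omega$.

Let $F=(F_1,\dots,F_n)$ be any nonzero functions, and put $\eta_F=\Omega(xF,t)-\Omega(x,t)$. On a pair of derivations $\partial,\delta$ it takes the value
\begin{multline}\label{eq:eta}
\eta_F(\partial,\delta)=\sum_id_i\bigl(\partial\log F_i\;\delta\log y_i-\delta\log F_i\;\partial\log y_i\bigr)\\
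+\sum_{i,k}d_ib_{ki}\;\partial\log F_i\;\delta\log F_k ,
\end{multline}
where $\partial\log F$ means $\partial F/F$. Write $\delta_j=y_j\,\partial/\partial y_j$. For the tuple $F$ of any element of $G$ we have
\begin{equation}\label{eq:sympl}
\eta_F(\delta_j,\delta_k)=0\qquad\text{for all }j,k.
\end{equation}

\section{Algebraicity of the factors}\label{s:alg}

In this section we prove Theorem~\ref{thm:main}. After scaling, $\theta\in\Z^n$. We give $y^\alpha$ the \emph{degree} $\theta\cdot\alpha$ and give each $x_i$ degree zero.

\subsection{The negative factor is a rational curve}

If the degrees occurring in $H\ne0$ are bounded below, let $\ini H$ be its homogeneous component of lowest degree. The operation $\ini$ is multiplicative. It is unchanged by $g_+$ and commutes with $g_0$.

Let $R_\theta\subseteq R$ be the subring of series in which only finitely many degrees occur. The homogeneous components of such a series may still have infinitely many terms. For $H=\sum_kH_k\in R_\theta$, with $H_k$ of degree $k$, put $H(z)=\sum_kH_kz^k\in R[z^{\pm1}]$. The map $H\mapsto H(z)$ is a ring homomorphism commuting with the $\delta_j$.

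\begin{prop}\label{prop:rational}
Suppose that $F_i=A_i/C_i$, where $A_i,C_i\in1+\fm$ have degrees bounded below. Then $g_-(x_i)=x_iA_i^-/C_i^-$ for some $A_i^-,C_i^-\in R_\theta\cap(1+\fm)$ whose nonconstant terms have negative degree. Moreover,
\begin{equation}\label{eq:middle}
g_0\Bigl(x_i\,\frac{\ini A_i^-}{\ini C_i^-}\Bigr)=x_i\,\frac{\ini A_i}{\ini C_i}.
\end{equation}
If $C_i=1$, one can take $C_i^-=1$.
\end{prop}

\begin{proof}
Splitting the logarithm by degree shows that each $H\in1+\fm$ is uniquely a product $H^-H^{\ge}$ in $1+\fm$, where the nonconstant terms of $H^-$ have negative degree and those of $H^\ge$ have nonnegative degree. If the degrees of $H$ are bounded below, so are those of $H^-=H/H^\ge$. In that case $H^-\in R_\theta$.

The automorphism $h=(g_+g_0)^{-1}$ does not lower degrees. So $\tilde A_i=h(x_iA_i)/x_i$ and $\tilde C_i=h(C_i)$ have degrees bounded below, and $g_-(x_i)/x_i=\tilde A_i/\tilde C_i$. All nonconstant terms of this quotient have negative degree. By uniqueness it equals $\tilde A_i^-/\tilde C_i^-$, and we take $A_i^-=\tilde A_i^-$ and $C_i^-=\tilde C_i^-$.

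Applying $g_+g_0$ to $g_-(x_i)C_i^-=x_iA_i^-$ gives $x_iA_i\cdot g_+g_0(C_i^-)=C_i\cdot g_+g_0(x_iA_i^-)$. Taking lowest components yields \eqref{eq:middle}.
\end{proof}

Let $L$ be an algebraic closure of $\Frac R$. The $\delta_j$ extend uniquely to $L$, and we extend derivations of $L$ to $L(z)$ by treating $z$ as a constant. The rational function $\Phi_i(z)=A_i^-(z)/C_i^-(z)$ takes the value $1$ at $z=\infty$. Hence
\begin{equation}\label{eq:Phi}
\Phi_i(z)=\prod_{a\in S}(1-\zeta_a/z)^{e_{a,i}},
\end{equation}
where $S$ is a finite set, the $\zeta_a\in L$ are distinct and nonzero, and each vector $e_a=(e_{a,i})_i\in\Z^n$ is nonzero. Since $A_i^-$ and $C_i^-$ are nonzero, no $\zeta_a$ equals $1$. We have
\begin{equation}\label{eq:values}
\frac{g_-(x_i)}{x_i}=\prod_a(1-\zeta_a)^{e_{a,i}},\qquad
U_i:=\frac{\ini A_i^-}{\ini C_i^-}=\prod_a(-\zeta_a)^{e_{a,i}}.
\end{equation}
The identity \eqref{eq:sympl} for $g_-$ becomes an identity in $R_\theta$ once denominators are cleared. Applying $H\mapsto H(z)$ gives
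\begin{equation}\label{eq:symplz}
\eta_\Phi(\delta_j,\delta_k)=0\quad\text{in }L(z),\qquad\text{for all }j,k.
\end{equation}

\subsection{Equations for the zeros and poles}

Define $\gamma_a=(d_ie_{a,i})_i\in\Z^n$ and $\sigma_{a'a}=\sum_{i,k}e_{a',k}\,b_{ki}d_i\,e_{a,i}$. The matrix $\sigma$ is skew-symmetric. Put
\begin{equation}\label{eq:kappa}
\kappa_a=\zeta_a^{\theta\cdot\gamma_a}\,y^{\gamma_a}\prod_{a'\ne a}(1-\zeta_{a'}/\zeta_a)^{\sigma_{a'a}}.
\end{equation}

By a \emph{variation} $\partial$ we mean any assignment of values $\partial y_i,\partial\zeta_a\in L$. It acts on the expressions \eqref{eq:Phi} and \eqref{eq:kappa} by the chain rule, with $\partial z=0$. Every derivation of $L$ gives a variation.

\begin{lem}\label{lem:residue}
For any variations $\partial$ and $\delta$,
\[
\eta_\Phi(\partial,\delta)=\sum_{a\in S}\frac{\partial\zeta_a\;\delta\log\kappa_a-\delta\zeta_a\;\partial\log\kappa_a}{\zeta_a-z}.
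\]
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:dlog}
\partial\log\Phi_i=\sum_a\frac{e_{a,i}\,\partial\zeta_a}{\zeta_a-z}.
\end{equation}
Substituting in \eqref{eq:eta} gives
\[
\eta_\Phi(\partial,\delta)=\sum_a\frac{\partial\zeta_a\,\delta\log y^{\gamma_a}-\delta\zeta_a\,\partial\log y^{\gamma_a}}{\zeta_a-z}
+\sum_{a,a'}\frac{\sigma_{a'a}\,\partial\zeta_a\,\delta\zeta_{a'}}{(\zeta_a-z)(\zeta_{a'}-z)}.
\]
There are no double poles, because $\sigma_{aa}=0$. By partial fractions and skew-symmetry, the second sum contributes
\[
\sum_{a'\ne a}\sigma_{a'a}\,\frac{\partial\zeta_a\,\delta\zeta_{a'}-\delta\zeta_a\,\partial\zeta_{a'}}{\zeta_{a'}-\zeta_a}
\]
to the coefficient of $1/(\zeta_a-z)$. In $\partial\zeta_a\,\delta\log\kappa_a-\delta\zeta_a\,\partial\log\kappa_a$, the terms that come from varying $\zeta_a$ inside $\kappa_a$ cancel. The remaining terms are exactly the two contributions just computed.
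\end{proof}

\begin{prop}\label{prop:equations}
Each $\kappa_a$ is algebraic over $\Bbbk$, and the matrix $(\partial\log\kappa_a/\partial\zeta_{a'})_{a,a'\in S}$ of partial derivatives of \eqref{eq:kappa} is invertible. Consequently, every $\zeta_a$ is algebraic over $\Bbbk(y)$.
\end{prop}

\begin{proof}
\emph{Step 1: the $\kappa_a$ are constant.}
Let $\delta_\theta=\sum_j\theta_j\delta_j$. By the definition of $H(z)$, we have $\delta_\theta\Phi_i=z\,\partial_z\Phi_i$. Compare the poles of the logarithmic derivatives, using \eqref{eq:dlog} and $e_a\ne0$. This gives $\delta_\theta\zeta_a=-\zeta_a$, and then \eqref{eq:kappa} gives $\delta_\theta\kappa_a=0$. By \eqref{eq:symplz} and Lemma~\ref{lem:residue},
\[
0=\eta_\Phi(\delta_\theta,\delta_j)=\sum_a\frac{-\zeta_a\,\delta_j\log\kappa_a}{\zeta_a-z}.
\]
Thus $\delta_j\kappa_a=0$ for all $j$ and $a$.

The coefficients of the minimal polynomial of $\kappa_a$ over $\Frac R$ are then also killed by every $\delta_j$. We check that such an element $A/C\ne0$ lies in $\Bbbk$. Since $C\,\delta_jA=A\,\delta_jC$ for all $j$, the series $A$ and $C$ have the same lexicographically least exponent. Let $c\in\Bbbk$ be the ratio of the corresponding coefficients. If $A-cC$ were nonzero, the same argument would apply to $(A-cC)/C$, although its numerator has a larger least exponent. So $A/C=c$. Hence $\kappa_a$ is algebraic over $\Bbbk$.

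\emph{Step 2: nondegeneracy.}
Let $\partial$ be a variation with $\partial y_i=0$ and $\partial\kappa_a=0$ for all $i$ and $a$. We must show that $\partial\zeta_a=0$. By Step 1 and Lemma~\ref{lem:residue}, $\eta_\Phi(\partial,\delta_j)=0$ for all $j$. By \eqref{eq:eta}, this says that
\[
\sum_id_i\,(\partial\log\Phi_i)\,M_{ij}(z)=0,\qquad
M_{ij}(z)=\delta_j\log y_i+\sum_kb_{ki}\,\delta_j\log\Phi_k .
\]
The matrix $M(z)$ is the identity at $z=\infty$, so it is invertible over $L(z)$. Therefore $\partial\log\Phi_i=0$ for all $i$. Now \eqref{eq:dlog} and $e_a\ne0$ give $\partial\zeta_a=0$.

\emph{Step 3.}
Let $\overline\Bbbk\subseteq L$ be the algebraic closure of $\Bbbk$. Any derivation of $\overline\Bbbk(y,\zeta)$ over $\overline\Bbbk(y)$ kills the $\kappa_a$ by Step 1, so it vanishes by Step 2. In characteristic zero, this means that the extension is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
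Write $F_i=A_i/C_i$ with $A_i$ and $C_i$ $\theta$-proper. By \eqref{eq:values} and Proposition~\ref{prop:equations}, $g_-$ is algebraic and $U_i\in\mathcal A$. By properness, $\ini A_i$ and $\ini C_i$ are polynomials. So \eqref{eq:middle} shows that $g_0(x_iU_i)\in\mathcal A$.

At $z=0$, the right-hand side of \eqref{eq:dlog} equals $\partial\log U_i$. Hence \eqref{eq:symplz} gives $\eta_U(\delta_j,\delta_k)=0$. The form $\eta_U$ also vanishes whenever one argument is $x_j\,\partial/\partial x_j$, taken at fixed $y$. Thus $\Omega(xU,t)$ and $\Omega(x,t)$ agree on the span of these $2n$ derivations, where $\Omega(x,t)$ is nondegenerate. It follows that the Jacobian matrix of the $2n$ elements $x_iU_i$, $t_i$ is invertible, so they are algebraically independent. By Lemma~\ref{lem:basis}, $g_0$ is algebraic.

Suppose now that $g$ is rational. A rational function in $1+\fm$ is a quotient of polynomials with constant term $1$, so the above applies for every rational $\theta$. Finally, $g_+$ sends $g_0g_-(x_i)\in\mathcal A$ to $g(x_i)\in\mathcal A$, and Lemma~\ref{lem:basis} shows that $g_+$ is algebraic.
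\end{proof}

\section{Generalized cluster scattering diagrams}\label{s:cluster}

In this section we prove Theorem~\ref{thm:cluster} by showing that the transport between the positive and negative chambers satisfies the hypothesis of Theorem~\ref{thm:main}. We take $\Bbbk=\Q(p_{i,s})$, with the $p_{i,s}$ indeterminates.

\subsection{Walls and theta functions}

A \emph{wall} is a rational polyhedral cone of codimension one in a hyperplane $\{\lambda_\alpha=0\}\subseteq\R^n$, with $\alpha\in\N^n$ primitive, together with a function $f\in1+y^\alpha\Bbbk[[y^\alpha]]$. Let $\nu$ be the primitive integer vector that is a positive multiple of $(\alpha_i/d_i)_i$. Crossing the wall toward $\lambda_\alpha<0$ acts by the element
\[
x^my^\beta\mapsto x^my^\beta f^{\nu\cdot(m+B\beta)}
\]
of $G$. The diagram $\fD$ is the consistent diagram obtained from the walls $(\{m_i=0\},P_i(y_i))$ by adding outgoing walls. It is the diagram of \cite[\S8.1]{BLM} for the exchange matrix $(\ell_jb_{ij})$ with principal frozen directions, after those directions are projected out.

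Let $C^\pm=\pm\R_{>0}^n$, and let $g\in G$ be the path-ordered product from $C^+$ to $C^-$. Given $m\in\R^n$, put $\theta=(m_i/d_i)_i$, so that $\theta\cdot\alpha=\lambda_\alpha(m)$. Let $u=(1,\dots,1)$. The line $m+su$ meets $\{\lambda_\alpha=0\}$ at a positive, zero or negative value of $s$ according as $\lambda_\alpha(m)$ is negative, zero or positive. So at each finite order, and for small $\varepsilon>0$, the factor $g_-$ is the path-ordered product from $C^+$ to $m+\varepsilon u$. Likewise $g_0$ is the product from $m+\varepsilon u$ to $m-\varepsilon u$. These are the two automorphisms in Theorem~\ref{thm:cluster}.

For $m\in\Z^n$ and a general point $Q$, the sum over broken lines is a theta function $\vartheta_{m,Q}=x^m\sum_\alpha c_\alpha y^\alpha$. Its \emph{support} is the set of $\alpha$ with $c_\alpha\neq0$. We write $\vartheta_{m,\pm}$ when $Q\in C^\pm$. Thus $\Theta$ is the set of $m$ for which $\vartheta_{m,+}$ has finite support. We use the following results of \cite[\S\S8--9]{BLM}, which extend those of \cite{GHKK}.
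\begin{enumerate}
\item[(F1)] The diagram can be chosen so that all wall-functions have coefficients in $\N[p_{i,s}]$. Hence the same is true of all theta functions.
\item[(F2)] Changing $Q$ transforms $\vartheta_{m,Q}$ by the path-ordered product. Also $\vartheta_{m,+}=x^m$ for $m\in\N^n$.
\item[(F3)] The product $\vartheta_{m,+}\vartheta_{m',+}$ is $\vartheta_{m+m',+}$ plus a formal combination of theta functions, multiplied by monomials in $t$, with coefficients in $\N[p_{i,s}]$.
\item[(F4)] The set $\Theta$ contains the lattice points of the cluster complex.
\end{enumerate}

\subsection{Reversing broken lines}

We need broken lines with rational endpoints, which may meet the singular locus. The following relaxed notion is convenient.

\begin{defn}
An \emph{admissible path} for $u_0\in\Z^n$ consists of times $\tau_1<\dots<\tau_r<0$, nonzero classes $\alpha_1,\dots,\alpha_r\in\N^n$, and a continuous path $\rho\colon(-\infty,0]\to\R^n$, subject to two conditions.
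\begin{enumerate}
\item Let $u_j=u_0+B(\alpha_1+\dots+\alpha_j)$. On the $j$-th linear piece, $\rho(\tau)=q_j-\tau u_j$ for some $q_j\in\R^n$, where $j=0,\dots,r$.
\item The point $\rho(\tau_j)$ lies in the relative interiors of finitely many walls contained in $\{\lambda_{\alpha_j}=0\}$. If $f$ is the product of their functions and $\nu$ is their normal, then $y^{\alpha_j}$ occurs in $f^{|\nu\cdot u_j|}$. In particular $\nu\cdot u_j=\nu\cdot u_{j-1}\ne0$.
\end{enumerate}
Its \emph{class} is $\sum_j\alpha_j$, and its \emph{endpoint} is $q_r$.
\end{defn}

Every broken line is an admissible path. Continuity and condition (2) give
\begin{equation}\label{eq:q}
q_{j-1}=q_j+|\tau_j|B\alpha_j,\qquad\lambda_{\alpha_j}(q_j)+|\tau_j|\,\lambda_{\alpha_j}(u_j)=0.
\end{equation}
So once the $\alpha_j$ are fixed, each $\tau_j$ is a rational linear function of the endpoint, and each $q_j$ is an invertible linear function of it. An admissible path therefore persists when its endpoint is moved slightly. For a general endpoint $Q$ it avoids the singular locus, and by (F1) its class then lies in the support of $\vartheta_{u_0,Q}$.

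\begin{lem}\label{lem:reverse}
Let $\rho$ be an admissible path for $u_0$, with class $\alpha$ and rational endpoint $Q$. For all sufficiently divisible integers $l>0$, there is an admissible path for $lQ$ with endpoint $lu_0$ whose class $\beta$ satisfies
\[
\lambda_\beta(u_0)=-l\,\lambda_\alpha(Q).
\]
\end{lem}

\begin{proof}
The $\tau_j$ are rational. Choose $l$ so that $lQ$ and all $l|\tau_j|$ are integral. For $s<0$ put $\tilde\rho(s)=l\,|s|\,\rho(1/s)$. Its linear pieces are $lu_j-s\,lq_j$, traversed in the order $j=r,\dots,0$. So it starts with exponent $lQ$ and ends at $lu_0$.

Its bends occur at positive multiples of the points $\rho(\tau_j)$, hence on the same walls. By \eqref{eq:q}, the $j$-th of these has class $l|\tau_j|\alpha_j$, and $|\nu\cdot lq_j|=l|\tau_j|\,|\nu\cdot u_j|$. Since $f$ has nonnegative coefficients, $y^{l|\tau_j|\alpha_j}$ occurs in $f^{|\nu\cdot lq_j|}$. Thus $\tilde\rho$ is admissible, with class $\beta=l\sum_j|\tau_j|\alpha_j$.

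Expanding the second equation of \eqref{eq:q} gives
\[
\lambda_{\alpha_j}(Q)+|\tau_j|\lambda_{\alpha_j}(u_0)+\sum_{i>j}|\tau_i|\,\omega(\alpha_j,\alpha_i)+|\tau_j|\sum_{i<j}\omega(\alpha_j,\alpha_i)=0.
\]
When we sum over $j$, the terms containing $\omega$ cancel by skew-symmetry. What remains is the stated identity.
\end{proof}

Similar reparametrizations of broken lines appear in \cite{CMN}. The next proposition is one half of theta reciprocity. That symmetry is proved in \cite{CMMM} when both sides are finite, whereas here finiteness is the point.

\begin{prop}\label{prop:proper}
Let $m$ lie in the interior of $\Theta_\R$, and let $\theta=(m_i/d_i)_i$. Then each series $F_i=g(x_i)/x_i$ is $\theta$-proper.
\end{prop}

\begin{proof}
Choose an open ball $V$ around $m$ whose points are combinations, with bounded nonnegative coefficients, of finitely many fixed elements of $\Theta$. By (F1) and (F3), there is a constant $c$ with the following property. If $Q\in V$ is rational and $l$ is sufficiently divisible, then
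\begin{equation}\label{eq:bound}
\lambda_\beta(u)\le lc\qquad\text{for all $\beta$ in the support of }\vartheta_{lQ,+}.
\end{equation}

Let $y^\alpha$ occur in $F_i$. By (F1) and (F2), it also occurs in $\prod_jF_j=\vartheta_{u,-}/x^u$. Take a general point $Q\in V$. The path-ordered product from $Q$ to $C^-$ involves only classes $\gamma$ with $\lambda_\gamma(Q)>0$. So the support of $\vartheta_{u,Q}$ contains a class $\alpha'$ with $\lambda_{\alpha'}(Q)\le\lambda_\alpha(Q)$.

Take a broken line for $u$ of class $\alpha'$ ending at $Q$, and move its endpoint to a nearby rational point $Q'\in V$. Lemma~\ref{lem:reverse} gives an admissible path for $lQ'$ that ends at $lu\in C^+$. Its class $\beta$ lies in the support of $\vartheta_{lQ',+}$, so \eqref{eq:bound} gives $\lambda_{\alpha'}(Q')\ge-c$. Letting $Q'\to Q$, we obtain $\lambda_\alpha(Q)\ge-c$. By continuity this holds for all $Q\in V$.

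For $Q=m-\varepsilon u\in V$ with $\varepsilon>0$, the inequality reads $\theta\cdot\alpha\ge\varepsilon\sum_i\alpha_i/d_i-c$. This proves properness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Combine Proposition~\ref{prop:proper} with Theorem~\ref{thm:main}. Specializing the $p_{i,s}$ commutes with the factorization and can only shrink supports, so the same argument applies afterwards.
\end{proof}

By (F4), the cone $\Theta_\R$ contains the convex hull of the cluster complex. If there is a reddening sequence, then both $C^+$ and $C^-$ are cluster chambers, and so $\Theta_\R=\R^n$.

\section{Equations in the acyclic case}\label{s:acyclic}

We now identify the vectors $e_a$ and the constants $\kappa_a$ for acyclic seeds, and then solve the equations in a family of examples.

\subsection{Proof of Theorem~\ref{thm:acyclic}}

Suppose that $b_{ij}\ge0$ for $i<j$. The orthants in which the first $j$ coordinates are positive and the others negative are cluster chambers. Consecutive ones are separated by initial walls. Hence $g=E_1\cdots E_n$, where $E_j$ multiplies $x_j$ by $P_j(y_j)$ and fixes $t$ and the other $x_i$. This gives \eqref{eq:acyclicF}.

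Apply Proposition~\ref{prop:rational} with $C_i=1$. Then $\Phi_i$ is a polynomial in $1/z$, so $e_{a,i}\ge0$. By \eqref{eq:middle} its degree is $h_i$. Put
\[
Y_k(z)=z^{\theta_k}y_k\prod_i\Phi_i(z)^{b_{ik}}.
\]

\emph{Step 1: the exchange relations are regular in $z$.}
Let $x_k'=x_k^{-1}\prod_{i>k}x_i^{-\ell_kb_{ik}}P_k(y_k)$. Put $D=\prod_{i>k}F_i^{-b_{ik}}$ and $\tilde y=y_k\prod_{i<k}F_i^{b_{ik}}$, which are polynomials. Up to a monomial in $x$,
\[
g(x_k')=F_k^{-1}D^{\ell_k}P_k(\tilde y/D).
\]
By \eqref{eq:acyclicF} we have $D\equiv1\pmod{F_k}$ and $P_k(\tilde y)=F_k$. So $g(x_k')$ is a Laurent polynomial.

It follows that $g_-(x_k')=(g_+g_0)^{-1}g(x_k')$ has degrees bounded below. Its degrees are also bounded above, because $g_-$ does not raise degrees. Hence
\begin{equation}\label{eq:regular}
\Phi_k(z)^{-1}\prod_{i>k}\Phi_i(z)^{-\ell_kb_{ik}}\;P_k(Y_k(z))\in R[z^{\pm1}].
\end{equation}

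\emph{Step 2: each zero is a root of an exchange polynomial.}
Fix $a\in S$, write $\zeta=\zeta_a$, and let $I=\{i:e_{a,i}>0\}$. We show, by descending induction on $k\in I$, that $b_{ik}=0$ for all $i\in I$ and that $P_k(Y_k)$ vanishes at $\zeta$ to order at least $e_{a,k}$.

By induction, $b_{ik}=0$ for $i\in I$ with $i>k$. So the middle factor of \eqref{eq:regular} is regular and nonzero at $\zeta$, which gives the required vanishing of $P_k(Y_k)$. In particular $Y_k(\zeta)$ is finite and nonzero. The order of $Y_k$ at $\zeta$ is $\sum_{i<k}e_{a,i}b_{ik}$, a sum of nonnegative terms. So these terms all vanish, and the induction is complete.

\emph{Step 3: the zeros are simple and distinct.}
The matrix $M(z)$ in the proof of Proposition~\ref{prop:equations} is $(\delta_j\log Y_i)$. Its determinant is the logarithmic Jacobian of $(x,t)\mapsto(x\Phi,t)$, which preserves $\Omega$ by \eqref{eq:symplz}. Therefore $\det M=1$.

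Write $w=z-\zeta$, and let $v$ be the row vector $(\delta_j\zeta)_j$. For $k\in I$, let $\mu_k\ge1$ be the order of $Y_k(z)-Y_k(\zeta)$ at $\zeta$. Put $\mu_k=0$ for $k\notin I$. For $k\in I$, the value $Y_k(\zeta)$ is a root of $P_k$, so it is killed by every $\delta_j$. Thus every row of $M$ has the form
\[
w^{\mu_k}\bigl(c_kv/w+\text{terms regular at }\zeta\bigr),\qquad c_k\in L.
\]
All the polar parts are proportional to $v$, so $\det M$ vanishes at $\zeta$ to order at least $\sum_k\mu_k-1$. Hence $I=\{k\}$ for a single $k$, and $\mu_k=1$. The roots of $P_k$ are simple, so Step 2 gives $e_{a,k}=1$.

We may therefore label the $\zeta_a$ as $\zeta_{k,a}$ with $1\le a\le h_k$, and they satisfy \eqref{eq:bethe}. The constant attached to $\zeta_{k,a}$ by \eqref{eq:kappa} is $Y_k(\zeta_{k,a})^{d_k}$. So nondegeneracy follows from Proposition~\ref{prop:equations}. The formulas for $g_-$ and $g_0$ are \eqref{eq:values} and \eqref{eq:middle}. \qed

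\subsection{Stars of Kronecker quivers}

\begin{exmp}\label{ex:star}
Take vertices $1,\dots,s$ followed by a last vertex $0$. Let $b_{i0}=-b_{0i}=m\ge2$, with all other entries zero, and let $d_i=1$ and $P_i=1+y_i$ for every vertex. Then $F_i=1+y_i$ for $1\le i\le s$, and $F_0=1+y_0\prod_{i=1}^s(1+y_i)^m$. Choose $\theta_i=-1$ for $1\le i\le s$ and $\theta_0=1$. Then $h_i=1$ and $h_0=sm-1$.

Write $\zeta_i$ for the zero of $\Phi_i$, and put $w=1/z$. The equations at the vertex $0$ say that $\Phi_0$ divides a polynomial of degree $sm$ in $w$:
\[
w+y_0\prod_i(1-\zeta_iw)^m=y_0\,\Phi_0\cdot(1-w/w_0).
\]
Comparing the coefficients of $w$ shows that $w_0\in-y_0(1+\fm)$. Put $R_i=(1-\zeta_iw_0)^{-1}$ and $\Pi=\prod_iR_i$. Evaluating at $w=w_0$ and at $w=1/\zeta_i$ gives
\[
w_0=-y_0\Pi^{-m},\qquad\Phi_0|_{z=\zeta_i}=R_i\Pi^{-m}.
\]
The equation at the vertex $i$ is then $\zeta_i=-y_iR_i^{-m}\Pi^{m^2}$. With $u_i=y_iy_0$, we obtain
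\begin{equation}\label{eq:R}
R_i=1+u_iR_i^{1-m}\,\Pi^{m(m-1)}.
\end{equation}

The form $\omega$ vanishes on $\theta^\perp$. So $g_0$ fixes the $u_i$ and acts by $g_0(x_i)=x_ie^{H_i}$ and $g_0(y_i)=y_ie^{-m\sum_jH_j}$, for some series $H_i$ in the $u_j$. The relation $g_0(-x_i\zeta_i)=x_iy_i$ becomes
\[
H_i-m\log R_i=m\sum_j(H_j-m\log R_j).
\]
Since $sm\ne1$, this forces $g_0(x_i)=x_iR_i^m$.

For $s=1$ we recover the central wall-function $R^m$ with $R=1+uR^{(m-1)^2}$, as in \cite{Rei11}. For general $s$, equation \eqref{eq:R} is of the kind found in \cite{RW}.
\end{exmp}

Write $g_0=\exp\sum_\alpha J_\alpha\xi_\alpha$. The series of the ray through a primitive class $\gamma$ is $f_\gamma(q)=\exp\sum_{k\ge1}kJ_{k\gamma}q^k$.

\begin{prop}\label{prop:trans}
In Example~\ref{ex:star}, let $s=m=2$ and let $y^\gamma=y_1y_2y_0^2$. Then
\[
q\,\frac{d}{dq}\log f_\gamma=\frac49\sum_{k\ge1}\binom{3k}{k}^2q^k .
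\]
In particular $f_\gamma$ is transcendental, although $g_0$ is algebraic.
\end{prop}

\begin{proof}
The number $kJ_{k\gamma}$ is the coefficient of $(u_1u_2)^k$ in $H_1=2\log R_1$. With $v_i=R_i-1$, equation \eqref{eq:R} reads $u_1=v_1/(R_1R_2^2)$ and $u_2=v_2/(R_1^2R_2)$. Formal residues are invariant under this change of variables, so
\begin{align*}
k^2J_{k\gamma}&=2\operatorname{Res}\,(u_1u_2)^{-k}\,d\log R_1\wedge d\log u_2\\
&=2\operatorname{Res}\frac{(1+v_1)^{3k-1}(1+v_2)^{3k-1}}{v_1^k\,v_2^{k+1}}\,dv_1\wedge dv_2
=2\binom{3k-1}{k-1}\binom{3k-1}{k}.
\end{align*}
This equals $\frac49\binom{3k}{k}^2$, which is asymptotic to a positive constant times $(729/16)^k/k$. The sum therefore grows logarithmically as $q$ increases to $16/729$. An algebraic function cannot do this, since it has a Puiseux expansion there. The logarithmic derivative of an algebraic function is algebraic, so $f_\gamma$ is transcendental.
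\end{proof}

\section{Applications}\label{s:apps}

We apply Theorem~\ref{thm:main} to the two enumerative theories usually attached to scattering diagrams, and then test its hypotheses.

\subsection{The tropical vertex}

Let $m_1,\dots,m_n\in\Z^2$ be primitive vectors that span $\R^2$ and lie in an open half-plane. Attach to the line $\R m_j$ a function $f_j(t_jX^{m_j})$, where $f_j$ is rational and $f_j(0)=1$. When the $f_j$ are products of binomials, the logarithms of the ray functions in the consistent completion are generating series of relative Gromov--Witten invariants \cite{GPS}.

\begin{cor}\label{cor:vertex}
Every ray function of the consistent completion is algebraic over $\Bbbk(t_1X^{m_1},\dots,t_nX^{m_n})$.
\end{cor}

\begin{proof}
Take $b_{ij}=\det(m_i,m_j)$ and $d_i=1$, and identify $X^a$ with $\prod_jx_j^{\det(m_j,a)}$. Then $y_j=t_jX^{m_j}$. Writing $m_\alpha=\sum_j\alpha_jm_j$, we have $\xi_\alpha(X^a)=\det(m_\alpha,a)\,y^\alpha X^a$. Since $m_\alpha\ne0$, the group $G$ acts faithfully, and its elements are the usual automorphisms of the tropical vertex.

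Let $g$ be the path-ordered product across the incoming halves of the lines. It is rational. By consistency, it is also the product across all outgoing directions, ordered by slope. Fix such a direction $-m$ with $m$ primitive, and put $\theta_j=\pm\det(m_j,m)$, with the sign that matches this order. By the uniqueness of \eqref{eq:fact}, $g_0$ acts by $X^a\mapsto X^af^{\det(m,a)}$, where $f$ is the product of all functions on $\R_{\le0}m$. Theorem~\ref{thm:main} shows that $f$ is algebraic. The factors of $f$ that come from initial lines are rational, so the added ray function is algebraic as well.
\end{proof}

\subsection{Donaldson--Thomas series}

Let $\Lambda$ be the Jacobian algebra of a finite quiver with a polynomial potential, with idempotents $e_1,\dots,e_n$. Take $d_i=1$, and let $B$ be the skew-symmetrized adjacency matrix. We use Bridgeland's stability scattering diagram, with the sign conventions of \cite[Theorems 1.2--1.4]{Bri}. Its transport $g\in G$ from $C^+$ to $C^-$ satisfies
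\[
F_i=\sum_\alpha\chi\bigl(\Quot_\alpha(\Lambda e_i)\bigr)\,y^\alpha,
\]
where $\Quot_\alpha$ parametrizes quotient modules of dimension vector $\alpha$. By the Harder--Narasimhan identity,
\[
g_0=\exp\sum_{\theta\cdot\alpha=0}J(\alpha,\theta)\,\xi_\alpha,
\]
where $J(\alpha,\theta)$ is Joyce's invariant of the stack of $\theta$-semistable modules of dimension vector $\alpha$. We call $g_0$ the \emph{Donaldson--Thomas series} at $\theta$. For an acyclic quiver, the series $g_0(x_i)/x_i$ are the generating functions of the Euler characteristics of framed moduli spaces \cite{Rei10}.

\begin{cor}\label{cor:DT}
The Donaldson--Thomas series at $\theta\in\Q^n$ is algebraic in each of the following cases.
\begin{enumerate}
\item The algebra $\Lambda$ is finite-dimensional.
\item The algebra $\Lambda$ is $\C[v_1,v_2,v_3]\rtimes\Z/n$, where $\Z/n$ acts with weights that are prime to $n$ and have sum zero modulo $n$, and $\sum_i\theta_i>0$.
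\end{enumerate}
\end{cor}

The case $n=3$ of (2), with weights $(1,1,1)$, is local $\mathbb P^2$.

\begin{proof}
In case (1), the $F_i$ are polynomials.

In case (2), the torus-fixed points of the Quot schemes are monomial ideals. So $F_i$ enumerates plane partitions, with each box colored by its character of $\Z/n$. Consider a plane partition with $k$ boxes. Divide the boxes $(a,b,c)\in\N^3$ into three classes, according to the first coordinate that is maximal.

In the first class, the boxes with given $(b,c)$ form an interval. If this interval is nonempty, then $(b+1)(c+1)(\max(b,c)+1)\le k$, and there are $O(k^{2/3})$ such pairs. The other two classes are treated in the same way. The weights are prime to $n$, so along each interval the numbers of boxes of any two colors differ by at most one. The exponent $\alpha$ of the plane partition therefore satisfies
\[
\theta\cdot\alpha=\frac kn\sum_i\theta_i+O(k^{2/3}).
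\]
So each $F_i$ is $\theta$-proper, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The hypotheses are needed}\label{ss:sharp}

In case (2) of Corollary~\ref{cor:DT}, setting every $y_j=q$ turns $F_i$ into MacMahon's function $\prod_{k\ge1}(1-q^k)^{-k}$, which is transcendental. So $g$ is transcendental. At $\theta=0$ all degrees are bounded below, but $g_0=g$. Properness therefore cannot be weakened to a lower bound.

For a wild rank-2 cluster scattering diagram over $\Q$, the rays with nontrivial function are dense in the Badlands; see \cite[Appendix B]{BLM} and the references there. Distinct irrational directions in that cone therefore give distinct factors $g_-$. There are only countably many algebraic series over $\Q$, so all but countably many of these factors are transcendental. The rationality of $\theta$ therefore cannot be dropped.

\end{document}
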